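\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\Span}{\operatorname{Span}}
\title{On the largest eigenvalue of oriented circulant graphs and Bohr's sine problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Let $A$ be a set of $n$ positive integers. We show that
$$\max_x \Big|\sum_{a\in A}\sin ax\Big| \geq c\,n^{1/2+1/400}$$
for an absolute constant $c>0$. To our knowledge, this is the first power improvement over the Parseval bound in a problem posed by Bohr in 1952. Equivalently, a regular circulant graph whose edges are short and oriented along the circle has an eigenvalue that exceeds the trace bound by a power of the degree.
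\end{abstract}
\maketitle

\section{Introduction}
Throughout, $A$ is a set of $n$ positive integers and
$$s(x)=\sum_{a\in A}\sin ax .$$
For $N\geq 4\max A$, let $G$ be the oriented graph on $\mathbb{Z}/N\mathbb{Z}$ with arcs $x\to x+a$ for $a\in A$. It is $2n$-regular and has $m=nN$ edges. The eigenvalues of its skew-adjacency matrix are the numbers $2i\,s(2\pi t/N)$. Their squared moduli add up to $2m$, so the spectral radius satisfies $\rho(G)\geq\sqrt{2n}$. In analytic language this is the Parseval bound
\begin{equation}\label{eq:parseval}
\|s\|_\infty\geq\sqrt{n/2}.
\end{equation}

In 1952, Bohr \cite{Bo} asked how small $\|s\|_\infty$ can be. Bourgain \cite{B} constructed sets with $\|s\|_\infty=O(n^{2/3})$; see also \cite[Chapter 6]{Ka}. Konyagin \cite{Ko} improved \eqref{eq:parseval} to
$$\|s\|_\infty\geq c\,(n\log n/\log\log n)^{1/2}.$$
We know of no later improvement on either side; see \cite{Br} for a recent account. Our main result shows that the correct exponent is larger than $1/2$.

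\begin{theorem}\label{thm:main}
There is an absolute constant $c>0$ such that every set $A$ of $n$ positive integers satisfies
$$\|s\|_\infty\geq c\,n^{1/2+1/400}.$$
\end{theorem}

By Bernstein's inequality, the maximum of $|s|$ over the points $2\pi t/N$ is at least $(1-\pi/4)\|s\|_\infty$. This gives the graph version.

\begin{corollary}
There is an absolute constant $c'>0$ such that $\rho(G)\geq c'n^{1/2+1/400}$ whenever $N\geq4\max A$.
\end{corollary}

Some restriction on the orientation is needed, since Paley tournaments are circulant and have $\rho=\sqrt{2n+1}$.

We now describe the work that led us to this problem. The conjecture of Bollob\'as and Nikiforov \cite{BN} limits the share of the trace $2m$ that the two largest eigenvalues of a graph can carry. Zhang \cite{Z} proved it for regular graphs by applying a positivity inequality to entrywise products of eigenvectors. It has since been proved for all graphs by Coutinho, Liu, Spier, Tang and Zhang \cite{CLSTZ}.

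Jin, Milojevi\'c, Tomon and Zhang \cite{JMTZ} used entrywise products of eigenvectors to find large cliques in graphs whose least eigenvalue is small in absolute value. For circulant graphs this gave a polynomial bound in Chowla's problem on the minimum of $\sum_{a\in A}\cos ax$. Bedert \cite{Be} obtained a polynomial bound independently, and the exponent has since been raised to $1/4$ \cite{Sh}. Bohr's problem is the oriented counterpart of Chowla's. Those results stay below the square root of the degree, whereas here the task is to pass it, and we use different tools.

The proof has two steps. We view $s$ as a bounded martingale whose conditional variances have non-negative Fourier coefficients. First we try to steer this martingale upwards, so gently that the variances do not notice. This succeeds unless, at many scales, the conditional variance comes close to its largest possible value. In the second step we show that these rare events have low additive dimension. Many of them can then be made to happen at once, which again makes $s$ too large.

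We use the following notation.
\begin{itemize}
\item $\TT=\mathbb{R}/2\pi\mathbb{Z}$ carries its Haar probability measure, and $\widehat u(\xi)=\int u(x)e^{-i\xi x}\,dx$.
\item A real trigonometric polynomial $u$ is \emph{positive definite} if $\widehat u\geq0$. In that case $|u(x)|\leq u(0)=\sum_\xi\widehat u(\xi)$. Its \emph{spectrum} is the support of $\widehat u$.
\item For $\ell>0$, the Fej\'er kernel $\Phi_\ell\geq0$ has coefficients $(1-|\xi|/\ell)_+$.
\item For a finite set $\Gamma\subset\mathbb{Z}$, $\Span\Gamma$ is the set of sums $\sum_{\gamma\in\Gamma}\varepsilon_\gamma\gamma$ with $\varepsilon_\gamma\in\{0,\pm1\}$.
\item The constants in $\lesssim$, $\gtrsim$, $\asymp$, and the constants $C,c_0,c_1$, are absolute and positive.
\end{itemize}

\section{Recap of Previous Work}
\subsection{Three facts from additive combinatorics}
The first is Chang's lemma \cite{Ch}. We recall its short proof on $\TT$.

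\begin{lemma}\label{lem:chang}
Let $E\subset\TT$ have positive measure and let $0<\eta\leq1$. The set
$$\Delta=\{\xi:|\widehat{1_E}(\xi)|\geq\eta|E|\}$$
lies in $\Span\Gamma$ for some $\Gamma$ with $|\Gamma|\leq2\eta^{-2}\log(1/|E|)$.
\end{lemma}
\begin{proof}
Let $\Gamma$ be a maximal subset of $\Delta$ with no nontrivial relation with coefficients in $\{0,\pm1\}$. Then $\Delta\subset\Span\Gamma$. Choose phases so that $f=\sum_{\gamma\in\Gamma}\cos(\gamma x+\theta_\gamma)$ has mean at least $\eta|\Gamma|$ on $E$. We have $e^{\eta y}\leq\cosh\eta+y\sinh\eta$ for $|y|\leq1$. Together with Jensen's inequality, this gives
$$|E|e^{\eta^2|\Gamma|}\leq\int e^{\eta f}\leq(\cosh\eta)^{|\Gamma|}\leq e^{\eta^2|\Gamma|/2}.\qedhere$$
\end{proof}

The second is a standard count of subset sums. A \emph{dyadic interval} means an interval $[2^i,2^{i+1})$ with $i\geq0$.

\begin{lemma}\label{lem:scales}
Let $R\geq1$ and $D\geq2$. Let $\mathcal P$ be a set of integer combinations of $R$ given integers, with coefficients at most $D$ in absolute value. For every integer $b$, the set $\{|p-b|:p\in\mathcal P\}$ meets $O(R\log(DR))$ dyadic intervals.
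\end{lemma}
\begin{proof}
If it meets $2t$ of them, we can pick $t$ nonzero elements of $\mathcal P-b$, each more than twice the previous one in absolute value. Their $2^t$ subset sums are distinct. Each sum is a combination of $b$ and the $R$ given integers with coefficients at most $tD$ in absolute value. So $2^t\leq(2tD+1)^{R+1}$, and the bound follows.
\end{proof}

The third concerns a Riesz-type product.

\begin{lemma}\label{lem:lock}
Let $d\geq1$ be an integer, let $|\Gamma|\leq d$, and put $D=2d^2$ and $\omega_\Gamma(x)=\prod_{\gamma\in\Gamma}\cos^{2D}(\gamma x/2)$. Let $u\not\equiv0$ be non-negative and positive definite. Let $\pi$ be the probability measure proportional to $u\omega_\Gamma$. Then $\widehat\pi(\delta)\geq1/2$ for all $\delta\in\Span\Gamma$.
\end{lemma}
\begin{proof}
The coefficients of $\cos^{2D}(y/2)$ are $4^{-D}\binom{2D}{D+h}$. For $|h|\leq D$,
$$\frac{\binom{2D+2}{D+1+h}}{4\binom{2D}{D+h}}=\frac{(2D+2)(2D+1)}{4((D+1)^2-h^2)}\geq1-\frac1{2D+2}.$$
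Fix $\gamma\in\Gamma$. All other factors of $u\omega_\Gamma$ are positive definite, so $\int\cos^2(\gamma x/2)\,d\pi\geq1-1/(2D+2)$.

For $\delta\in\Span\Gamma$ we have $|\sin(\delta x/2)|\leq\sum_{\gamma}|\sin(\gamma x/2)|$. Hence
$$\widehat\pi(\delta)=1-2\int\sin^2(\delta x/2)\,d\pi\geq1-\frac{2d^2}{2D+2}\geq\frac12.\qedhere$$
\end{proof}

\subsection{The heat martingale}
Suppose that $\|s\|_\infty\leq S$. Let $P_\tau e^{i\xi x}=e^{-\xi^2\tau}e^{i\xi x}$ be the heat semigroup, and put $s_\tau=P_\tau s$. The derivative
$$s_\tau'(x)=\sum_{a\in A}ae^{-a^2\tau}\cos ax$$
is positive definite. The derivative of the heat kernel on $\mathbb{R}$ has $L^1$ norm $(\pi\tau)^{-1/2}$. Evaluating $s_\tau'$ at $0$ therefore gives
\begin{equation}\label{eq:basic}
\sum_{a\in A}a\sqrt\tau\,e^{-a^2\tau}\leq S\qquad(\tau>0).
\end{equation}
In particular,
\begin{equation}\label{eq:dyadic}
\tau\|s'_\tau\|_2^2\leq S,\qquad |A\cap[y,2y]|\lesssim S\quad(y>0).
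\end{equation}

For $0\leq\tau\leq1$, let $X_\tau=X_1+\sqrt2B_{1-\tau}$. Here $X_1$ is uniform on $\TT$ and $B$ is an independent standard Brownian motion. \emph{Time runs from $\tau=1$ down to $\tau=0$.} Each $X_\tau$ is uniform.

By It\^o's formula, for a trigonometric polynomial $u$ the process $(P_{\tau-\tau'}u)(X_\tau)$, $\tau\geq\tau'$, is a martingale. The covariation of two such martingales has density twice the product of the $x$-derivatives. In particular,
$$M_\tau=s_\tau(X_\tau)$$
is a martingale of mean zero, bounded by $S$, with quadratic variation $2s_\tau'(X_\tau)^2\,d\tau$.

Its conditional variances are positive definite and at most $S^2$, so their Fourier coefficients add up to at most $S^2$. This is a form of Fefferman's condition for BMO functions with non-negative coefficients \cite{SS}.

\section{Large conditional variances at many scales}
By \eqref{eq:parseval} it is enough to prove Theorem \ref{thm:main} for large $n$. Suppose for a contradiction that $n$ is large and $\|s\|_\infty\leq S$, where
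$$S=n^{1/2+1/400},\qquad K=\frac{S^2}{n}=n^{1/200},\qquad T=\frac{n}{24S}=\frac S{24K},\qquad k=\lceil K^{27}\rceil .$$

The total variance is
$$v=\int_0^12\|s'_\tau\|_2^2\,d\tau=\frac12\sum_{a\in A}(1-e^{-2a^2})\in[n/3,n/2].$$
Choose $1=\tau_0>\tau_1>\dots>\tau_k=0$ so that each interval $I_j=[\tau_j,\tau_{j-1}]$ contributes $v/k$ to this integral. By \eqref{eq:dyadic},
\begin{equation}\label{eq:long}
\log(\tau_{j-1}/\tau_j)\geq\frac{n}{6kS}\geq n^{1/3}\qquad(j<k).
\end{equation}
For $\tau\in I_j$, the variance of $M_{\tau_j}$ given $X_\tau=x$ is
$$V_j(x,\tau)=\int_{\tau_j}^\tau2P_{\tau-\sigma}[(s'_\sigma)^2](x)\,d\sigma\leq S^2.$$

\begin{proposition}\label{prop:hot}
There is an absolute constant $c_1\in(0,1]$ for which the following holds. For $\gtrsim k/K^2$ indices $j$, there is $\tau\in I_j$ such that the set $\{x:V_j(x,\tau)\geq c_1T^2\}$ has measure at least $n^{-2}$.
\end{proposition}
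\begin{proof}
\textbf{Step 1: the times at which we steer.} For $\sigma\in I_j$ put
$$w_j(\sigma)=\sigma P_{\tau_{j-1}-\sigma}[(s_\sigma')^2](0).$$
By positive definiteness, $w_j(\sigma)$ bounds the conditional mean of $\sigma s_\sigma'(X_\sigma)^2$ given any value of $X_{\tau_{j-1}}$. Moreover,
$$\int_{I_j}2w_j(\sigma)\,\frac{d\sigma}{\sigma}=V_j(0,\tau_{j-1})\leq S^2.$$
Let $\theta=6kKS$ and $O_j=\{\sigma\in I_j:w_j(\sigma)\leq\theta\}$. Then $I_j\setminus O_j$ has $d\sigma/\sigma$-measure at most $S^2/(2\theta)$. By \eqref{eq:dyadic}, it contributes at most $S^3/\theta=n/(6k)$ to $v$.

Let $L_j$ be the martingale $\int1_{O_j}\,dM$ on $I_j$, started from $0$. Its total quadratic variation is
$$Y_j=\int_{O_j}2s_\sigma'(X_\sigma)^2\,d\sigma.$$
Put
$$U_j(x)=\EE[Y_j\mid X_{\tau_{j-1}}=x],\qquad W_j(x)=\EE[Y_j^2\mid X_{\tau_{j-1}}=x].$$
By the Markov property, $U_j$ and $W_j$ are built from the functions $s'_\sigma$ by products, heat operators and integration. So they are positive definite trigonometric polynomials. The Markov property also gives
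$$\EE[Y_j^2\mid X_{\tau_{j-1}}]\leq4\,\EE\Big[\int_{O_j}s_\sigma'(X_\sigma)^2V_j(X_\sigma,\sigma)\,d\sigma\Bigm|X_{\tau_{j-1}}\Big].$$
We conclude that
\begin{equation}\label{eq:UW}
U_j(0)\leq S^2,\qquad W_j(0)\leq2S^4,\qquad\sum_j\int U_j\geq\frac n6,
\end{equation}
and
\begin{equation}\label{eq:Wmean}
\int W_j\leq4\int_{I_j}\int s_\sigma'(x)^2V_j(x,\sigma)\,dx\,d\sigma .
\end{equation}

\textbf{Step 2: steering.} Let $L_j^\dagger$ be $L_j$ stopped when its absolute value reaches $T/2$. We use the same symbol for its final value. Set $\mathcal D_0=1$ and
$$\mathcal D_j=\prod_{h\leq j}(1+L_h^\dagger/T).$$
These random variables are positive and have mean $1$. For every bounded continuous martingale $Z$,
\begin{equation}\label{eq:telescope}
\EE[\mathcal D_jZ_{\tau_j}]-\EE[\mathcal D_{j-1}Z_{\tau_{j-1}}]=\frac1T\,\EE\big[\mathcal D_{j-1}\langle L_j^\dagger,Z\rangle\big],
\end{equation}
where the bracket is the covariation over $I_j$.

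Take $Z=M$. Since $\langle L_j^\dagger,M\rangle=\langle L_j^\dagger,L_j^\dagger\rangle$ and $|M|\leq S$, summing over $j$ gives
$$\sum_j\EE\big[\mathcal D_{j-1}(L_j^\dagger)^2\big]\leq ST=\frac n{24}.$$
The final values satisfy $(L_j^\dagger)^2\geq L_j^2-4T^{-2}\max_{I_j}L_j^4$. Indeed, either no stopping occurs, or the right side is at most $0$. The Burkholder--Davis--Gundy inequality \cite[Chapter IV]{RY} bounds the conditional mean of $\max L_j^4$ by a constant times that of $Y_j^2$. Therefore
\begin{equation}\label{eq:gain}
\sum_j\EE\big[\mathcal D_{j-1}\,(U_j-CT^{-2}W_j)(X_{\tau_{j-1}})\big]\leq\frac n{24}.
\end{equation}

\textbf{Step 3: steering barely changes $U_j$ and $W_j$.} Fix $j$ and an integer $\xi\neq0$. Apply \eqref{eq:telescope} on $I_1,\dots,I_{j-1}$ to the martingale
$$Z_\tau=\exp\big(i\xi X_\tau-\xi^2(\tau-\tau_{j-1})\big),$$
which has mean zero. For $\sigma\in O_h$, conditioning on the process up to time $\tau_{h-1}$ and applying Cauchy--Schwarz gives
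$$\EE\big[\mathcal D_{h-1}|s_\sigma'(X_\sigma)|\big]\leq\sqrt{\theta/\sigma}.$$
Hence
$$\big|\EE[\mathcal D_{j-1}e^{i\xi X_{\tau_{j-1}}}]\big|\leq\frac{2\sqrt\theta}T\int_{\tau_{j-1}}^1\frac{|\xi|e^{-\xi^2(\sigma-\tau_{j-1})}}{\sqrt{\sigma-\tau_{j-1}}}\,d\sigma\leq\frac{2\sqrt{\pi\theta}}T=:\varepsilon .$$

By \eqref{eq:UW} and positive definiteness, we may replace each expectation in \eqref{eq:gain} by an integral over $\TT$. The total error is
$$\lesssim k\varepsilon\,(S^2+S^4/T^2)\lesssim k\varepsilon K^3n\lesssim n\sqrt{k^3K^9/S}.$$
This is $o(n)$, because $k^3K^9\asymp K^{90}=n^{0.45}$. So \eqref{eq:UW} and \eqref{eq:gain} yield
\begin{equation}\label{eq:Wlarge}
\sum_j\int W_j\geq c_0T^2n
\end{equation}
for some $c_0\in(0,1]$.

\textbf{Step 4: locating the large variances.} Let $c_1=c_0/2$, and call $j$ \emph{hot} if it has the property in the proposition. By Cauchy--Schwarz, $\|s_\sigma'\|_\infty^2\leq2n\|s_\sigma'\|_2^2$. So if $j$ is not hot, \eqref{eq:Wmean} gives
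$$\int W_j\leq4\Big(c_1T^2+\frac{2S^2}{n}\Big)\frac v{2k}\leq(c_1T^2+2K)\frac nk .$$
For every $j$, it gives $\int W_j\leq S^2n/k$. Since $K=o(T^2)$, comparison with \eqref{eq:Wlarge} shows that at least $c_0T^2k/(4S^2)\gtrsim k/K^2$ indices are hot.
\end{proof}

Next we turn these large variances into additive structure.

\begin{proposition}\label{prop:structure}
There are an integer $d\asymp K^4\log n$ and a set $\mathcal J$ of $\gtrsim K^{25}$ indices with the following properties. For each $j\in\mathcal J$ there are reals $0<\alpha_j\leq\beta_j$ and a set $\Gamma_j$ of at most $d$ integers such that:
\begin{enumerate}
\item[(a)] $\alpha_{j'}\geq n\beta_j$ whenever $j<j'$ are in $\mathcal J$;
\item[(b)] with $A_j=A\cap[\alpha_j,\beta_j]$, there are $\gtrsim S^2/K^2$ pairs $(a,b)\in A_j^2$ with $a-b\in\Span\Gamma_j$ and $|a-b|\lesssim\alpha_jK^2\log n$.
\end{enumerate}
\end{proposition}
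\begin{proof}
Let $\mathcal J$ consist of the hot indices $j<k$ of the more popular parity. Fix $j\in\mathcal J$, with its time $\tau$ and its set $E$ from Proposition \ref{prop:hot}. Put $u=\tau-\tau_j>0$.

Write $s_\sigma'=\operatorname{Re}H_\sigma$, where $H_\sigma=\sum_aae^{-a^2\sigma}e^{iax}$. Using $(s'_\sigma)^2\leq|H_\sigma|^2$ and integrating in $\sigma$, we get
$$V_j(x,\tau)\leq\sum_{a,b\in A}c(a,b)\cos((a-b)x),$$
where
$$c(a,b)=e^{-(a^2+b^2)\tau_j}\,e^{-(a-b)^2u}\,(1-e^{-2abu})\in[0,1].$$
We have $2(s_\sigma')^2=|H_\sigma|^2+\operatorname{Re}H_\sigma^2$, and both summands are positive definite. Hence
$$\sum_{a,b}c(a,b)\leq2V_j(0,\tau)\leq2S^2.$$

Put
$$g=\frac{200S^2}{c_1T^2}\asymp K^2,\qquad\alpha_j=\frac1{g\sqrt u},\qquad\beta_j=\frac{\log n}{\sqrt{\tau_j}}.$$
If $a<\alpha_j$, then $a^2u\leq1$, and so $c(a,b)\leq2e\,(a\sqrt u)(b\sqrt u)e^{-b^2u/2}$. Applying \eqref{eq:basic} at times $g^2u$ and $u/2$ gives
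$$\sum_{a<\alpha_j}a\sqrt u\leq\frac{eS}g,\qquad\sum_bb\sqrt u\,e^{-b^2u/2}\leq\sqrt2\,S.$$
Thus the pairs with $\min(a,b)<\alpha_j$ have total weight at most $42S^2/g\leq c_1T^2/4$. The pairs with $\max(a,b)>\beta_j$ or $|a-b|>g\alpha_j\log n$ have total weight at most $n^2e^{-\log^2n}\leq1$.

Let $\Pi\subset A_j^2$ be the set of remaining pairs. Then
$$\sum_{(a,b)\in\Pi}c(a,b)\cos((a-b)x)\geq\frac{c_1T^2}2\qquad(x\in E).$$
In particular $\alpha_j\leq\beta_j$.

Average this inequality over $E$, and let $\Delta$ be as in Lemma \ref{lem:chang} with $\eta=c_1T^2/(8S^2)\asymp K^{-2}$. The pairs with $a-b\notin\Delta$ contribute at most $2\eta S^2=c_1T^2/4$. So at least $c_1T^2/4$ pairs in $\Pi$ have $a-b\in\Delta$. Since $|E|\geq n^{-2}$, Lemma \ref{lem:chang} gives (b).

Finally, $\alpha_j\geq1/(g\sqrt{\tau_{j-1}})$, and distinct indices in $\mathcal J$ differ by at least $2$. So (a) follows from \eqref{eq:long}.
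\end{proof}

\section{Proof of Theorem 1.1}
We keep the notation of Proposition \ref{prop:structure}. The plan is to build a measure that makes many of the sets $A_j$ coherent at once. The next lemma limits how coherent they can be.

\begin{lemma}\label{lem:upper}
Let $\pi$ be a probability measure on $\TT$ whose density is a positive definite trigonometric polynomial, and let $A^*\subset A$. Call $b\in A$ \emph{bad} if $\widehat\pi(a+b)\neq0$ for some $a\in A^*$. If there are at most $S$ bad elements, then
$$\sum_{a,b\in A^*}\widehat\pi(a-b)\leq9S^2 .$$
\end{lemma}
\begin{proof}
Let $F=\sum_{a\in A^*}e^{iax}$, and take norms in $L^2(\pi)$. The sum in the statement is $\|F\|^2$. We have
$$\int2i\,s\,\overline F\,d\pi=\sum_{a\in A^*,\,b\in A}\widehat\pi(a-b)-\sum_{b\in A}\ \sum_{a\in A^*}\widehat\pi(a+b).$$
The left side has modulus at most $2S\|F\|$. The first sum on the right is at least $\|F\|^2$, since $\widehat\pi\geq0$. In the second, the inner sum vanishes unless $b$ is bad, and it always equals $\int e^{-ibx}\overline F\,d\pi\leq\|F\|$. Hence $\|F\|^2\leq3S\|F\|$.
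\end{proof}

For $j\in\mathcal J$ define
$$\ell_j=\alpha_j/4,\qquad\nu_j=\omega_{\Gamma_j}*\Phi_{\ell_j},\qquad J_j=[\alpha_j/100,\,100\beta_j],$$
with $\omega_{\Gamma_j}$ and $D=2d^2$ as in Lemma \ref{lem:lock}. Each $\nu_j$ is non-negative and positive definite. Its frequencies lie in $(-\ell_j,\ell_j)$, and they are combinations of $\Gamma_j$ with coefficients at most $D$ in absolute value. By (a),
\begin{equation}\label{eq:lower}
\sum_{h\in\mathcal J,\ h<j}\ell_h\leq\frac{\alpha_j}{100},
\end{equation}
and each dyadic interval meets at most one of the windows $J_j$.

\subsection*{Choosing the indices}
Let $r=\lceil C_*K^4\log n\rceil$, where $C_*$ is a large absolute constant fixed at the end. Let $H\lesssim rd\log n$ be the bound from Lemma \ref{lem:scales} for $R=rd$. Split $\mathcal J$ into $r$ consecutive groups of nearly equal size. We have
$$r^2H^2\lesssim_{C_*}K^{24}\log^8n=o(|\mathcal J|),$$
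so each group has far more than $rH^2$ elements.

We choose one index from each group, starting with the highest group and moving down. At a given step, let $\mathcal P$ be the sumset of the spectra of the $\nu_h$ already chosen, with $\mathcal P=\{0\}$ at the first step. Put
$$\mathcal B=\{b\in A:\ b\leq p\leq2b\text{ for some }p\in\mathcal P\}.$$
By Lemma \ref{lem:scales} and \eqref{eq:dyadic}, $|\mathcal B|\lesssim HS$. We choose $j$ in the current group so that
\begin{enumerate}
\item[(i)] no $p\in\mathcal P$ has $|p|\in J_j$;
\item[(ii)] at most $S/r$ elements $b\in\mathcal B$ satisfy $(\mathcal P-b)\cap J_j\neq\emptyset$.
\end{enumerate}
By Lemma \ref{lem:scales}, (i) fails for at most $H$ indices. By the same lemma, each $b$ is counted in (ii) for at most $H$ indices. So (ii) fails for at most $|\mathcal B|Hr/S\lesssim rH^2$ indices, and a choice exists. We write $\mathcal P_j$ and $\mathcal B_j$ for the sets in use when $j$ is chosen.

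Let $\mathcal J^*$ be the set of the $r$ chosen indices. Put
$$\nu=\prod_{j\in\mathcal J^*}\nu_j,\qquad A^*=\bigcup_{j\in\mathcal J^*}A_j,$$
and let $\pi$ be the probability measure proportional to $\nu$.

\subsection*{There are few bad elements}
Suppose that $\widehat\pi(a+b)\neq0$, where $a\in A_j$, $j\in\mathcal J^*$ and $b\in A$. Then $a+b=p+q$, where $p\in\mathcal P_j$ and $q$ is a sum of frequencies of the $\nu_h$ with $h\leq j$. By \eqref{eq:lower}, $|q|\leq\alpha_j/2$. Hence
$$p-b=a-q\in[\alpha_j/2,\,2\beta_j]\subset J_j .$$
In particular $p>b$ and $p\geq\alpha_j/2$. By (i), this forces $p>100\beta_j$, and then $b\geq p-2\beta_j\geq p/2$. So $b$ lies in $\mathcal B_j$ and is counted in (ii).

There are therefore at most $S$ bad elements. The sets $A_j$ are disjoint and $\widehat\pi\geq0$, so Lemma \ref{lem:upper} gives
\begin{equation}\label{eq:up}
\sum_{j\in\mathcal J^*}\ \sum_{a,b\in A_j}\widehat\pi(a-b)\leq9S^2 .
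\end{equation}

\subsection*{Each chosen set is coherent}
Fix $j\in\mathcal J^*$. Write $\ell=\ell_j$ and $\omega=\omega_{\Gamma_j}$, and put
$$u=\prod_{h\in\mathcal J^*\setminus\{j\}}\nu_h,\qquad u_0=u*\Phi_\ell.$$
By (i) and \eqref{eq:lower}, every frequency $\xi$ of $u$ has either $|\xi|\leq\ell/8$ or $|\xi|>\ell$. So $u_0$ has its spectrum in $[-\ell/8,\ell/8]$, and $0\leq\widehat{u_0}\leq\widehat u$. For every integer $\delta$,
$$\widehat\nu(\delta)=\sum_\xi\widehat u(\xi)\,\widehat\omega(\delta-\xi)\Big(1-\frac{|\delta-\xi|}\ell\Big)_+ .$$
This shows that $\widehat\nu(0)=\widehat{u_0\omega}(0)$, and that $\widehat\nu(\delta)\geq\frac38\,\widehat{u_0\omega}(\delta)$ for $|\delta|\leq\ell/2$. Let $\pi_j$ be the probability measure proportional to $u_0\omega$. Then
\begin{equation}\label{eq:compare}
\widehat\pi(\delta)\geq\tfrac38\,\widehat{\pi_j}(\delta)\qquad(|\delta|\leq\ell/2).
\end{equation}

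By Lemma \ref{lem:lock}, every pair in Proposition \ref{prop:structure}(b) has $\widehat{\pi_j}(a-b)\geq1/2$. Let $F_t$ be the sum of $e^{iax}$ over $a\in A_j\cap[t\ell/2,(t+1)\ell/2)$. The two elements of such a pair lie in intervals whose indices differ by at most some $t_0\asymp K^2\log n$. Since $\widehat{\pi_j}\geq0$, Cauchy--Schwarz in $L^2(\pi_j)$ gives
$$\frac{S^2}{K^2}\lesssim\sum_{|t-t'|\leq t_0}\langle F_t,F_{t'}\rangle\leq(2t_0+1)\sum_t\|F_t\|^2 .$$
The last sum involves only differences smaller than $\ell/2$. So \eqref{eq:compare} yields
$$\sum_{a,b\in A_j}\widehat\pi(a-b)\gtrsim\frac{S^2}{K^4\log n},$$
with an implied constant that does not depend on $C_*$.

Summing over the $r$ chosen indices, the left side of \eqref{eq:up} is $\gtrsim C_*S^2$. For $C_*$ large this contradicts \eqref{eq:up}, and Theorem \ref{thm:main} follows. \qed

\section{Difficulties Ahead}
We have not optimized the constant $1/400$, and the true exponent is still undetermined: it lies between $1/2+1/400$ and $2/3$.

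The following heuristic suggests that Bourgain's exponent $2/3$ is correct. By \eqref{eq:dyadic}, the set $A$ occupies $\gtrsim n/S$ dyadic intervals. In the extremal situation each of them contains about $S$ frequencies, which contribute an oscillation of size $\sqrt S$. If all these oscillations could be given the same sign, we would get $S\gtrsim n/\sqrt S$, that is, $S\gtrsim n^{2/3}$.

There are two obstacles to making this precise with our method. First, Step 3 of Proposition \ref{prop:hot} needs the steering to be weak, while aligning every scale requires steering at full strength. Second, Chang's lemma is efficient only for conditional variances close to the maximum $S^2$. Rare variances of intermediate size would have to be handled by a different argument.

\end{document}
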